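\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\CC}{Carnot-Carath\'eodory}

\begin{document}

\title{Carnot Metrics, H\"older Equivalence and Curvature Pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C17, 53C20; Secondary 37D20, 53D10}

\begin{abstract}
We construct expanding maps of Heisenberg nilmanifolds whose Lyapunov exponents escape the $2:1$ resonance imposed by the \CC{} structure, and we give two applications. First, we disprove Gromov's H\"older equivalence conjecture. For every $m\geq 1$ there is a homeomorphism from $\R^{2m+1}$ onto the Heisenberg group $H^{2m+1}$ which is locally $\alpha$-H\"older for some $\alpha>\frac12$. For $m\geq2$, every $\alpha<\frac{m}{m+1}$ occurs. Second, complex hyperbolic space of complex dimension at least three is quasi-isometric to a strictly quarter-pinched manifold, and the pinching can be made to tend to $1$ as the dimension grows.
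\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The dilations $\delta_\la$ of the Heisenberg group $H=H^{2m+1}$ stretch the horizontal directions by $\la$ and the center by $\la^2$. The same ratio appears in two geometric statements. The identity map from Euclidean space to $H$, with its \CC{} metric $d_C$, is locally $\frac12$-H\"older. And the complex hyperbolic space $\C\mathbf H^{m+1}$, whose horospheres are copies of $H$, has curvatures between $-4$ and $-1$. It has long been asked whether either constant can be improved.

Connell, Nguyen and Spatzier \cite{CNS} showed how this ratio enters smooth dynamics. They compare the derivative of a map preserving a horizontal distribution with the graded automorphism that it induces on the tangent cone. In a graded frame the derivative is block triangular, and the brackets determine the diagonal blocks from the horizontal one. This produces resonances between Lyapunov exponents. At a fixed point with Heisenberg tangent cone, the exponent transverse to the distribution is twice the mean of the horizontal exponents \cite[Theorem 1.3]{CNS}.

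Our results go in the opposite direction. In a graded frame the resonance is carried by a single matrix entry, the component along the center of the image of the center. We compose dilations with diffeomorphisms for which this entry is small, or for which it vanishes along with the next few entries that could replace it. The top Lyapunov exponent then falls below its resonant value, and both constants above improve.

\subsection{Expanding Maps}

Let $\Gamma<H$ be the integer lattice and $M=\Gamma\backslash H$. We give $H$ a left invariant Riemannian metric $g$, with distance $d$. For an integer $\La\geq2$, a \emph{$\La$-map} is a $C^\infty$ diffeomorphism $F:H\to H$ such that
\[
F(\gamma p)=\delta_\La(\gamma)F(p)\qquad\text{for all }\gamma\in\Gamma,\ p\in H.
\]
It descends to a self-covering of $M$ homotopic to the one induced by $\delta_\La$.

\begin{theorem}[Failure of the Resonance]\label{thm:expanding}\leavevmode
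\begin{enumerate}
\item Let $m\geq2$. There is $C>0$ such that for every large integer $\la$, and $\La=\la^m$, there is a $\La$-map $F$ with
\[
C^{-1}\La\,|u|\leq |DF(u)|\leq C\La^{1+\frac1m}|u|\qquad\text{for all }u\in TH.
\]
\item Let $m\geq 1$. There are $\La\ge 2$, $b<2$ and a $\La$-map $F$ with $2|u|\leq|DF(u)|\leq\La^b|u|$ for all $u\in TH$.
\end{enumerate}
\end{theorem}

Part (2) is a short perturbation argument. Part (1) rests on Theorem \ref{thm:isotropic}, which moves certain foliations of $M$ containing the central circles to foliations tangent to the contact structure.

\subsection{H\"older Equivalence}

Let $\alpha(m)$ be the supremum of the $\alpha$ for which some open subset of $\R^{2m+1}$ admits an $\alpha$-H\"older homeomorphism onto an open subset of $(H,d_C)$. Gromov \cite{Gromov96} posed the problem of computing this number and proved
\[
\tfrac12\leq\alpha(m)\leq\tfrac{m+1}{m+2}.
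\]
The following is known as his H\"older equivalence conjecture (see e.g. \cite{HMS}).

\begin{conjecture}\label{conj}
$\alpha(m)=\frac12$ for every $m\geq1$.
\end{conjecture}

Le Donne and Z\"ust \cite{LZ} showed that an embedded surface in $H^3$ with H\"older exponent above $\frac12$ would have to be very irregular. Wenger and Young \cite{WY} constructed proper $\alpha$-H\"older maps $\R^3\to H^3$ of degree one for every $\alpha<\frac23$, but their construction does not give injective maps. As far as I know, no homeomorphism with exponent above $\frac12$ was known for any $m$. The conjecture fails in every dimension.

\begin{theorem}\label{thm:holder}
For every $m\geq1$ there are $\alpha>\frac12$, $C>0$ and a homeomorphism $\psi:H\to H$, commuting with $\Gamma$, such that
\[
d_C(\psi(p),\psi(q))\leq C\,d(p,q)^\alpha\qquad\text{whenever } d(p,q)\leq1.
\]
If $m\geq2$, then $\alpha$ may be any number in $(\frac12,\frac m{m+1})$. Hence
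\[
\alpha(1)>\frac12,\qquad\text{and}\qquad \frac m{m+1}\leq\alpha(m)\leq\frac{m+1}{m+2}\quad\text{for } m\geq2.
\]
\end{theorem}

Thus Gromov's upper bound is asymptotically sharp: $1-\alpha(m)=\frac1m+O(\frac1{m^2})$. I do not determine the exact value of $\alpha(m)$ for any $m$.

\subsection{Curvature Pinching}

A related question of Gromov asks for the best pinching of a negatively curved manifold in a given quasi-isometry class. In particular, is $\frac14$ optimal for the rank one symmetric spaces of nonconstant curvature? Pansu studied this problem through $L^p$-cohomology \cite{Pansu08}, and gave a positive answer for $\C\mathbf H^2$ in the preprint \cite{Pansu09}. For $\C\mathbf H^{m+1}$ the answer is also positive among metrics invariant under a cocompact lattice, by Hern\'andez \cite{Hernandez} and Yau-Zheng \cite{YZ}, and among left invariant metrics on $H\rtimes\R$, by Eberlein-Heber \cite{EH}. In general it is negative.

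\begin{theorem}\label{thm:pinching}
Let $m\geq2$ and $\eps>0$. Then $\C\mathbf H^{m+1}$ is quasi-isometric to a complete simply connected Riemannian manifold of dimension $2m+2$ whose sectional curvatures satisfy
\[
-\Big(1+\frac1m+\eps\Big)^2\leq\kappa\leq-1.
\]
\end{theorem}

For $\C\mathbf H^3$ the ratio of the curvature bounds is as close to $\frac49$ as we like. The order $\frac1m$ cannot be improved. Indeed, by Pansu's bound on conformal dimension \cite{Pansu89}, any such manifold with $-b^2\leq\kappa\leq-1$ has $(2m+1)b\geq 2m+2$.

\medskip
Several ingredients come from earlier work. Wenger and Young already obtain H\"older maps by iterating a self-similar construction with a good Lipschitz constant. The limit in Section \ref{sec:holder} is Shub's conjugacy between expanding maps \cite{Shub}. Lemma \ref{lem:twist} is a version of Nash's twist \cite{Nash}, which Gromov adapted to differential forms \cite{Gromov86}. The additional point here is that the twist is realized by diffeomorphisms and is exact along a foliation.

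\section{Background}

\subsection{Geometry: Heisenberg Groups}

Let $V=\C^m$ with the symplectic form $\omega(v,v')=\operatorname{Im}\sum\bar v_jv_j'$. Then $H=V\times\R$ with product
\[
(v,z)(v',z')=\big(v+v',\,z+z'+\tfrac12\omega(v,v')\big).
\]
We set $\Gamma=\Z[i]^m\times\frac12\Z$ and $\delta_\la(v,z)=(\la v,\la^2z)$, so $\delta_\la\Gamma\subset\Gamma$ for integers $\la$. The form $\theta=dz-\frac12\omega(v,dv)$ is a left invariant contact form with $d\theta=-\omega$.

Left invariant vector fields identify every tangent space of $H$ or $M$ with $V\oplus\R Z$, where $Z=\partial_z$ and $V=\ker\theta$. We take $g$ to be the standard inner product on this sum. In this frame
\begin{equation}\label{eq:Delta}
D\delta_\la=\la\Delta,\qquad\text{where}\quad \Delta|_V=\mathrm{id},\quad \Delta Z=\la Z.
\end{equation}
The distance $d_C$ is left invariant, and $\delta_\la$ multiplies it by $\la$. Both $d$ and $d_C$ are proper and induce the usual topology. So a bound on $d(p,q)$ gives a bound on $d_C(p,q)$, and conversely.

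\subsection{Topology: Gray Stability and Convex Integration}

We will use two standard theorems.

\begin{theorem}[Gray, see {\cite[Theorem 2.2.2]{Geiges}}]\label{thm:gray}
If $\beta_s$, $s\in[0,1]$, is a smooth path of contact forms on a closed manifold, then there is an isotopy $\Psi_s$ starting at the identity with $\Psi_s^*\beta_0$ a positive multiple of $\beta_s$.
\end{theorem}

The isotopy is the flow of a vector field given by a formula in $\beta_s$. It therefore depends smoothly on any further parameters.

Let $\mc R$ be a subset of the bundle of $1$-jets of sections of a vector bundle $\mc A$. A \emph{formal solution} is a continuous section of $\mc R$, and a \emph{solution} is a smooth section of $\mc A$ whose $1$-jet lies in $\mc R$. A \emph{principal subspace} is an affine space of jets of the form $\{j+\zeta\otimes w: w\in\mc A_x\}$, where $j$ is a jet and $\zeta$ a nonzero covector at $x$.

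\begin{theorem}[Gromov \cite{Gromov86}, see {\cite[Theorem 18.4.1]{EM}}]\label{thm:convex}
Suppose $\mc R$ is open and meets each principal subspace in the empty set, in the whole subspace, or in the complement of an affine subspace of codimension at least two. Then every formal solution is homotopic to a solution. Two solutions that are homotopic through formal solutions are homotopic through solutions.
\end{theorem}

This is a special case of the $h$-principle for open ample relations.

\section{Isotropic Foliations of Heisenberg Nilmanifolds}\label{sec:isotropic}

Throughout this section $m\geq2$, and we set $k=m-1$ and $r=m-2$. Let $P$ be the compact manifold of orthonormal frames $e=(e_1,\dots,e_k)$ in $V$ with $\omega(e_i,e_j)=0$ for all $i,j$. Write $E_j(e)=\operatorname{span}(e_1,\dots,e_j)$, with $E_0(e)=0$.

\begin{theorem}[Isotropic Foliation Theorem]\label{thm:isotropic}
There is a smooth family $\Psi_e$, $e\in P$, of diffeomorphisms of $M$, isotopic as a family to the identity, such that at every point
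\[
D\Psi_e\big(\R Z\oplus E_r(e)\big)\subset V.
\]
\end{theorem}

We treat all parameters at once by working on $M\times P$. Vector fields are tangent to $M$, forms are sections of $\bigwedge T^*M$ over $M\times P$, and $d$ is the differential along $M$. In particular $e_1,\dots,e_r,Z$ are commuting vector fields on $M\times P$. Let
\[
\mc E=\operatorname{span}(e_1,\dots,e_r),\qquad \mc F=\mc E\oplus\R Z,
\]
and let $\mc A\supset\mc A'$ be the annihilators of $\mc E$ and $\mc F$ in $T^*M$. They have ranks $2m+1-r$ and $2m-r$. The Lie derivatives $\Lie_i=\Lie_{e_i}$, $1\leq i\leq r$, preserve the sections of both. For a $1$-form $\beta$ we put
\[
\|\beta\|_{\mc E}=\sup\Big(|\beta|+\sum_{i=1}^r|\Lie_i\beta|\Big).
\]

By Gray stability, it suffices to deform $\theta$ through contact forms to a form that vanishes on $\mc F$. We first find such a deformation with a much weaker condition in place of the contact condition. We then follow it by contact forms.

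\subsection{Free Forms}

\begin{definition}
A section $\beta$ of $\mc A$ is \emph{free} if $\beta,\Lie_1\beta,\dots,\Lie_r\beta$ are linearly independent at every point.
\end{definition}

\begin{lemma}\label{lem:path}
There is a path $\beta^s$, $s\in[0,1]$, of smooth free sections of $\mc A$, continuous in the $C^1$ topology, with $\beta^0=\theta$ and $\beta^1(Z)=0$.
\end{lemma}

\begin{proof}
Freeness is an open relation on $1$-jets of sections of $\mc A$, and likewise of $\mc A'$. We check the hypothesis of Theorem \ref{thm:convex}. Adding $\zeta\otimes w$ to a jet changes $\Lie_i\beta$ by $\zeta(e_i)w$. If $\zeta$ vanishes on $\mc E$, nothing changes. Otherwise, after a change of basis in $\mc E_x$, only $\Lie_1\beta$ changes. The relation is then either empty, or it asks that $\Lie_1\beta$ avoid a subspace of dimension $r$. This subspace has codimension at least $2m-2r=4$.

The map $j^1\beta\mapsto(\beta,\Lie_1\beta,\dots,\Lie_r\beta)$ is a surjective morphism of vector bundles. So up to homotopy a formal solution is an $(r+1)$-tuple of pointwise independent sections. The form $\theta$ is free and gives the tuple $(\theta,\nu_1,\dots,\nu_r)$, where $\nu_i=-\omega(e_i,\cdot)$.

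Let $\nu_k=-\omega(e_k,\cdot)$. Since the frame $e$ is isotropic, $\nu_1,\dots,\nu_k$ are independent sections of $\mc A'$. Theorem \ref{thm:convex} gives a free section $\beta^1$ of $\mc A'$ that is formally homotopic to $(\nu_k,\nu_1,\dots,\nu_r)$. The tuples
\[
\big((1-s)\theta+s\nu_k,\ \nu_1,\dots,\nu_r\big)
\]
then show that $\theta$ and $\beta^1$ are formally homotopic in $\mc A$. Now apply Theorem \ref{thm:convex} again.
\end{proof}

\begin{definition}
A \emph{phase} is a pair $(U,t)$, where $U\subset M\times P$ is an open coordinate ball and $t$ is a smooth function near $\overline U$ with $dt|_{\mc E}=0$ and $dt(Z)\neq0$. It is \emph{adapted} to a section $\beta$ of $\mc A$ if $dt,\beta,\Lie_1\beta,\dots,\Lie_r\beta$ are linearly independent at every point of $\overline U$.
\end{definition}

For a fixed phase, being adapted is an open condition on $\beta$ in the norm $\|\cdot\|_{\mc E}$.

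\begin{lemma}\label{lem:string}
There are phases $(U_l,t_l)$ and functions $\chi_l\in C_c^\infty(U_l)$, $1\leq l\leq L$, such that the forms
\[
\sigma_0=\theta,\qquad\sigma_l=\sigma_{l-1}+\chi_l\,dt_l
\]
satisfy $\sigma_L|_{\mc F}=0$, and each $(U_l,t_l)$ is adapted to $\sigma_{l-1}$.
\end{lemma}

\begin{proof}
Take the path of Lemma \ref{lem:path} and fix $s_0\in[0,1]$. At any point $x$, the forms $\beta^{s_0},\Lie_i\beta^{s_0}$ span a proper subspace of $\mc A_x$. So $\mc A_x$ has a basis of covectors that lie outside this subspace and do not vanish on $Z$. As $\mc E$ is integrable, they are the differentials at $x$ of functions constant along $\mc E$. On a small ball about $x$ these functions are phases adapted to $\beta^{s_0}$, and their differentials trivialize $\mc A$.

Cover $M\times P$ by finitely many such balls. Using a partition of unity, we can write any section $\varrho$ of $\mc A$ as a sum $\sum\chi_l\,dt_l$ over this fixed finite list of phases, with $\|\chi_l\|_{C^1}\leq C\|\varrho\|_{C^1}$. Apply this to $\varrho=\beta^{s'}-\beta^s$ with $s,s'$ close to $s_0$. All the partial sums $\beta^s+\sum_{l\leq j}\chi_l\,dt_l$ are then $C^1$ close to $\beta^{s_0}$, so every phase in the list is adapted to them.

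Thus $s_0$ has a neighborhood in which any two forms of the path are joined by a string of the required kind. By compactness of $[0,1]$, such a string joins $\beta^0$ to $\beta^1$.
\end{proof}

\subsection{The Twist}

The next lemma realizes one step of the string by contact forms.

\begin{lemma}\label{lem:twist}
Let $\beta$ be a contact form vanishing on $\mc E$, let $(U,t)$ be a phase adapted to $\beta$, and let $\chi\in C_c^\infty(U)$. Then there are contact forms $\beta'$, joined to $\beta$ by piecewise smooth paths of contact forms, such that
\[
\beta'|_{\mc F}=(\beta+\chi\,dt)|_{\mc F}
\]
and $\|\beta'-\beta-\chi\,dt\|_{\mc E}$ is as small as we like.
\end{lemma}

\begin{proof}
\emph{Step 1: a symplectic plane in the level sets of $t$.}
On $U$ define $X\in\ker\beta$ by requiring $d\beta(X,\cdot)=dt$ on $\ker\beta$. Since $\Lie_i\beta=d\beta(e_i,\cdot)$ and the phase is adapted, the fields $e_1,\dots,e_r,X$ are independent. They span an isotropic subbundle $I$ of $(\ker\beta,d\beta)$, because
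\[
d\beta(e_i,e_j)=-\beta([e_i,e_j])=0,\qquad d\beta(X,e_i)=dt(e_i)=0.
\]
The symplectic bundle $I^\perp/I$ has rank $2(m-r-1)=2$, and it is trivial since $U$ is contractible. So there are sections $A,B$ of $I^\perp$ with $d\beta(A,B)=1$. Both are annihilated by $\beta$, by $dt$, and by each $d\beta(e_i,\cdot)$.

We also choose $1$-forms $\eta_1,\dots,\eta_r$ on $U$ with $\eta_i(e_j)=\delta_{ij}$ and $\eta_i(X)=0$. The last condition says that $dt$ and $\eta_i$ pair to zero under the inverse of $d\beta|_{\ker\beta}$, that is,
\begin{equation}\label{eq:poisson}
\beta\wedge dt\wedge\eta_i\wedge(d\beta)^{m-1}=0.
\end{equation}

\emph{Step 2: the diffeomorphism.}
Choose $a\in C_c^\infty(U)$ equal to $1$ on the support of $\chi$. On $U\times S^1$, with angle coordinate $s$, consider the vector field
\[
W=a\cos s\,A+2\chi\sin s\,B
\]
and its flow $\phi^\tau$. This flow preserves $s$ and $t$. For small $\eps>0$ let $\Theta_\eps(x)$ be the $U$-component of $\phi^\eps(x,t(x)/\eps^2)$, and extend $\Theta_\eps$ by the identity.

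The map $\Theta_\eps$ preserves $t$. On each level set of $t$ it is the time $\eps$ map of a vector field from a fixed compact family. Hence it is a diffeomorphism with Jacobian $1+O(\eps)$. It is isotopic to the identity, as one sees by replacing $\phi^\eps$ with $\phi^\tau$ for $0\leq\tau\leq\eps$. So $\beta_\eps=\Theta_\eps^*\beta$ is joined to $\beta$ through contact forms, and
\begin{equation}\label{eq:volume}
\beta_\eps\wedge(d\beta_\eps)^m=(1+O(\eps))\,\beta\wedge(d\beta)^m.
\end{equation}

To compute $\beta_\eps$, regard $\beta$ as a form on $U\times S^1$ and put $\gamma=\Lie_W\beta=d\beta(W,\cdot)$. Then $\gamma$ vanishes on $\mc E$, on $W$ and on $\partial_s$. Moreover
\[
(\Lie_W\gamma)(\partial_s)=\gamma(\partial_sW)=d\beta(W,\partial_sW)=2\chi.
\]
By Taylor's formula $(\phi^\eps)^*\beta=\beta+\eps\gamma+\frac12\eps^2\Lie_W\gamma+O(\eps^3)$, with smooth remainder. We substitute $s=t/\eps^2$ and $ds=dt/\eps^2$ to get
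\begin{equation}\label{eq:expansion}
\beta_\eps=\beta+\chi\,dt+\eps\gamma+\eps y\,dt+\eps^2\mu .
\end{equation}

Here the function $y$ and the forms $\gamma,\mu$ are \emph{tame}. By this we mean that they arise by substituting $s=t/\eps^2$ into objects that are smooth in $(x,s,\eps)\in U\times S^1\times[0,1]$ and supported over a fixed compact subset of $U$. If $\varrho$ is tame, then so is its $s$-derivative $\dot\varrho$, and
\begin{equation}\label{eq:tame}
\varrho=O(1),\qquad\Lie_i\varrho=O(1),\qquad d\varrho=\eps^{-2}\,dt\wedge\dot\varrho+O(1).
\end{equation}
The middle estimate holds because $dt(e_i)=0$.

\emph{Step 3: the correction along $\mc F$.}
Put $q_i=\mu(e_i)$. Since $dt(Z)\neq0$, there is a unique tame function $h$ for which
\[
\pi=\eps h\,dt+\eps^2\sum_iq_i\eta_i
\]
agrees on $Z$ with $\eps\gamma+\eps y\,dt+\eps^2\mu$. The two forms also agree on $\mc E$, where $\gamma$ and $dt$ vanish. Hence $\beta'=\beta_\eps-\pi$ equals $\beta+\chi\,dt$ on $\mc F$. By \eqref{eq:expansion} and \eqref{eq:tame}, $\|\beta'-\beta-\chi\,dt\|_{\mc E}=O(\eps)$.

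\emph{Step 4: the correction preserves the contact condition.}
Let $b_\tau=\beta_\eps-\tau\pi$ for $\tau\in[0,1]$. From \eqref{eq:expansion}, \eqref{eq:tame} and $dt\wedge dt=0$ we obtain, uniformly in $\tau$ and for $0\le j\leq m$,
\begin{align*}
b_\tau&=\beta+O(1)\,dt+O(\eps), & (db_\tau)^j&=(d\beta)^j+dt\wedge O(\eps^{-1})+O(\eps),\\
\pi&=O(\eps)\,dt+O(\eps^2), & d\pi&=dt\wedge\Big(\sum_i\dot q_i\eta_i+O(\eps)\Big)+O(\eps^2).
\end{align*}
Every term of size $\eps^{-1}$ contains $dt$. It is therefore killed by the terms of $\pi$ and $d\pi$ that contain $dt$, and the remaining terms of $\pi$ and $d\pi$ are $O(\eps^2)$. Consequently
\begin{align*}
-\partial_\tau\big(b_\tau\wedge(db_\tau)^m\big)&=\pi\wedge(db_\tau)^m+m\,b_\tau\wedge d\pi\wedge(db_\tau)^{m-1}\\
&=m\sum_i\dot q_i\;\beta\wedge dt\wedge\eta_i\wedge(d\beta)^{m-1}+O(\eps).
\end{align*}
The sum vanishes by \eqref{eq:poisson}. Together with \eqref{eq:volume}, this shows that every $b_\tau$ is a contact form when $\eps$ is small. So $\beta'=b_1$ is as required.
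\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isotropic}]
Take the forms $\sigma_l$ of Lemma \ref{lem:string}. We claim that for each $l$ there are contact forms $\beta_l$, joined to $\theta$ through contact forms, that equal $\sigma_l$ on $\mc F$ and have $\|\beta_l-\sigma_l\|_{\mc E}$ arbitrarily small.

For $l=0$ take $\theta$. If $\beta_{l-1}$ is close enough to $\sigma_{l-1}$, then $(U_l,t_l)$ is adapted to $\beta_{l-1}$. Lemma \ref{lem:twist} with $\chi=\chi_l$ then gives $\beta_l$, and the two errors add. This proves the claim.

The form $\beta_L$ vanishes on $\mc F$. Theorem \ref{thm:gray}, applied with parameter $e$ to the finitely many smooth pieces of the path, gives $\Psi_e$ such that $\Psi_e^*\theta$ is a multiple of $\beta_L$.
\end{proof}

\begin{remark}
The restriction $\dim\mc F\leq m-1$ is essential in Step 1. For foliations of dimension $m$ the bundle $I^\perp/I$ is zero and there is no plane in which to twist. This accounts for the gap between $\frac m{m+1}$ and $\frac{m+1}{m+2}$ in Theorem \ref{thm:holder}.
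\end{remark}

\section{Expanding Maps Below the Resonance}

We now compose the diffeomorphisms $\Psi_e$ with dilations. By \eqref{eq:Delta}, a tangent vector gains an extra factor $\la$ whenever it meets a dilation with a definite component along $Z$. We arrange that a vector which has gained this factor stays nearly horizontal during the next $m-1$ dilations.

\subsection{Dimension at Least Five}

\begin{proof}[Proof of Theorem \ref{thm:expanding}(1)]
Use the isotopy to lift the family of Theorem \ref{thm:isotropic} to diffeomorphisms of $H$ commuting with $\Gamma$. We still call them $\Psi_e$. By compactness of $M\times P$, the derivatives of $\Psi_e^{\pm1}$ in the point and in $e$ are bounded. All constants below depend only on this family, and not on $\la$.

The distribution $\R Z\oplus E_r(e)$ is integrable and $\Psi_e^*\theta$ vanishes on it, so $\Psi_e^*d\theta$ vanishes on it as well. Hence the $k$ vectors
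\[
D_p\Psi_e(Z),\ D_p\Psi_e(e_1),\ \dots,\ D_p\Psi_e(e_{k-1})
\]
span an isotropic subspace of $V$. Applying the Gram-Schmidt process to them, we get a smooth $\Gamma$-invariant map $\mc G:H\times P\to P$ with
\begin{equation}\label{eq:flag}
E_j(\mc G(p,e))=D_p\Psi_e\big(\R Z\oplus E_{j-1}(e)\big),\qquad1\leq j\leq k.
\end{equation}

Write $\delta=\delta_\la$. We define frame fields $\mathbf e_j:H\to P$ and maps $\Phi_j,f_j:H\to H$ inductively. Let $\mathbf e_1$ be constant, and for $1\leq j\leq k$ set
\[
\Phi_j(p)=\Psi_{\mathbf e_j(p)}(p),\qquad f_j=\delta\circ\Phi_j,\qquad\mathbf e_{j+1}(f_j(p))=\mc G(p,\mathbf e_j(p)).
\]
To see that this makes sense, suppose that $\mathbf e_j$ is invariant under the lattice $\delta^j\Gamma$ and that $\|D\mathbf e_j\|=O(\la^{-1})$. Then
\begin{equation}\label{eq:frozen}
D_p\Phi_j=D_p\Psi_e\big|_{e=\mathbf e_j(p)}+O(\la^{-1}).
\end{equation}
So for large $\la$ the map $\Phi_j$ is a local diffeomorphism with $\|(D\Phi_j)^{-1}\|=O(1)$. It commutes with $\delta^j\Gamma$, and so it descends to a covering map of a closed manifold. Since $H$ is simply connected, $\Phi_j$ is a diffeomorphism. Hence $\mathbf e_{j+1}$ is well defined and invariant under $\delta^{j+1}\Gamma$. Finally $\|Df_j^{-1}\|=O(\la^{-1})$, which gives $\|D\mathbf e_{j+1}\|=O(\la^{-1})$.

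The composition $F=f_k\circ\dots\circ f_1\circ\delta$ contains $k+1=m$ dilations, and it is a $\La$-map for $\La=\la^m$. Fix $p\in H$. Put $p_1=\delta p$ and $p_{j+1}=f_j(p_j)$, and write $e^j=\mathbf e_j(p_j)$ and $A_j=D_{p_j}\Phi_j$. By \eqref{eq:Delta},
\[
D_pF=\la^m\,\Delta A_k\Delta\cdots A_1\Delta .
\]
The lower bound follows, since $\|\Delta^{-1}\|\leq1$ and the $A_j^{-1}$ are bounded.

For the upper bound, let $u_0$ be a unit vector and $u_j=A_j\Delta u_{j-1}$. We claim that for $0\leq j\leq k$,
\begin{equation}\label{eq:claim}
u_j=\la w_j+\rho_j,\qquad\text{with }w_j\in E_j(e^{j+1})\text{ and }|w_j|,|\rho_j|=O(1).
\end{equation}
For $j=0$ take $w_0=0$. Assume \eqref{eq:claim} for $j-1$. As $\Delta$ fixes $w_{j-1}\in V$, we have
\[
\Delta u_{j-1}=\la w'+O(1),\qquad\text{where }w'=w_{j-1}+\theta(\rho_{j-1})Z\in\R Z\oplus E_{j-1}(e^j).
\]
By \eqref{eq:frozen}, $u_j=\la\,D_{p_j}\Psi_{e^j}(w')+O(1)$. By \eqref{eq:flag}, $D_{p_j}\Psi_{e^j}(w')$ lies in $E_j(e^{j+1})$. This proves the claim.

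Since $w_k\in V$, we conclude that $|\Delta u_k|=O(\la)$. Thus $\|D_pF\|=O(\la^{m+1})=O(\La^{1+1/m})$.
\end{proof}

\subsection{Dimension Three}

For $m=1$ Theorem \ref{thm:isotropic} is not available. We can still make the central entry of the derivative smaller than $1$, by replacing the central circles with thin spirals. The argument works for all $m$.

\begin{lemma}\label{lem:spiral}
There are $\tau<1$ and a diffeomorphism $\Psi$ of $H$, commuting with $\Gamma$, such that $|\theta(D\Psi(Z))|\leq\tau$ everywhere.
\end{lemma}

\begin{proof}
The flow of $Z$ makes $M$ a principal circle bundle over a torus, with fibers of length $\frac12$. Cover the torus by trivializing open sets $U_1,\dots,U_L$. Over $U_l$ choose a function $\varphi_l$ with values in the unit circle and $Z\varphi_l=4\pi i\varphi_l$. Choose real functions $\chi_l\in C_c^\infty(U_l)$ without common zeros, and set
\[
w=\sum_{l=1}^L\chi_l\,\varphi_l^{\,l}:M\to\C\subset V.
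\]
The terms have different frequencies along the fibers. So the mean of $\omega(w,Zw)$ over a fiber is $c=4\pi\sum l\chi_l^2$, which is positive everywhere. Choose a smooth function $\zeta$ on $M$ with $Z\zeta=\frac12(\omega(w,Zw)-c)$. This is possible since the right side has mean zero on each fiber.

Define $\Psi(p)=p\cdot(\eps w(p),\eps^2\zeta(p))$. It commutes with $\Gamma$, and for small $\eps$ it is a diffeomorphism. It maps the curve $p\cdot(0,t)$ to the curve $p\cdot(\eps w,t+\eps^2\zeta)$, where $w$ and $\zeta$ are evaluated at $p\cdot(0,t)$. By left invariance of $\theta$,
\[
\theta(D\Psi(Z))=1+\eps^2Z\zeta-\tfrac12\eps^2\omega(w,Zw)=1-\tfrac12\eps^2c .
\]
For small $\eps$ this lies in a compact subinterval of $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expanding}(2)]
Take $\Psi$ from Lemma \ref{lem:spiral}, let $C_0$ bound $\|D\Psi^{\pm1}\|$, and fix $\tau'\in(\tau,1)$. Put $K=2C_0/\tau'$ and define the norm $|v+zZ|_*=K|v|+|z|$ on $V\oplus\R Z$. For $f=\delta_\la\circ\Psi$ and $v\in V$ we have
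\[
|Df(v)|_*\leq\Big(\frac{C_0}\la+\frac{C_0}K\Big)\la^2|v|_*,\qquad|Df(Z)|_*\leq\Big(\frac{KC_0}\la+\tau\Big)\la^2 .
\]
So for a large integer $\la\geq 2C_0$ we get $|Df(u)|_*\leq\tau'\la^2|u|_*$ and $|Df(u)|\geq2|u|$ for all $u$. In the original norm, $\|Df^n\|\leq C(\tau'\la^2)^n$ with $C$ independent of $n$. Choose $n$ with $C(\tau')^n<1$. Then $F=f^n$ is a $\La$-map for $\La=\la^n$, and $\sup\|DF\|<\La^2$.
\end{proof}

\section{Application: H\"older Equivalence}\label{sec:holder}

We now read off the regularity of the conjugacy between $F$ and the dilation.

\begin{proposition}\label{prop:conjugacy}
Let $F$ be a $\La$-map with $\mu|u|\leq|DF(u)|\leq L|u|$ for all $u$, where $\mu>1$. Then there is a homeomorphism $\psi$ of $H$, commuting with $\Gamma$, such that $\psi\circ F=\delta_\La\circ\psi$ and
\[
d_C(\psi(p),\psi(q))\leq C\,d(p,q)^{\log\La/\log L}\qquad\text{whenever }d(p,q)\leq1.
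\]
\end{proposition}

\begin{proof}
Write $\delta=\delta_\La$. The function $d_C(F(p),\delta p)$ is continuous and $\Gamma$-invariant, so it is bounded by some $C_0$. The maps $\psi_n=\delta^{-n}\circ F^n$ commute with $\Gamma$, and
\[
d_C(\psi_{n+1}(p),\psi_n(p))\leq C_0\La^{-n-1}.
\]
They converge uniformly to a continuous map $\psi$ that commutes with $\Gamma$, satisfies $\psi\circ F=\delta\circ\psi$, and moves points a bounded $d_C$-distance.

Suppose $L^{-n-1}<d(p,q)\leq L^{-n}$ with $n\geq0$. Then $d(F^np,F^nq)\leq1$, so $d_C(\psi F^np,\psi F^nq)$ is bounded by a constant $C_1$. Hence $d_C(\psi(p),\psi(q))\leq C_1\La^{-n}$. This is the H\"older estimate.

If $\psi(p)=\psi(q)$, then $\psi(F^np)=\psi(F^nq)$ for all $n$, and so $d(F^np,F^nq)$ is bounded. But $F^{-1}$ is $\mu^{-1}$-Lipschitz for $d$, so $d(F^np,F^nq)\geq\mu^nd(p,q)$. Thus $p=q$. So $\psi$ is injective and proper, and it is a homeomorphism by invariance of domain.
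\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:holder}]
Apply Proposition \ref{prop:conjugacy} to the maps of Theorem \ref{thm:expanding}. Part (2) gives the exponent $1/b>\frac12$. Part (1) gives the exponent $\log\La/\log(C\La^{1+1/m})$, which tends to $\frac m{m+1}$ as $\la\to\infty$. Since $d$ is locally bi-Lipschitz to the Euclidean distance on $V\times\R$, the lower bounds on $\alpha(m)$ follow. The upper bound is Gromov's \cite{Gromov96}.
\end{proof}

\section{Application: Curvature Pinching}

The manifold of Theorem \ref{thm:pinching} is a mapping telescope of $F$, and its curvatures are governed by the expansion rates of $F$. We first make the geometry of the level sets negligible by scaling them up, a familiar device (cf. \cite{BK}).

\begin{lemma}\label{lem:curvature}
Let $h_t$, $t\in[0,T]$, be a smooth family of metrics on a closed manifold, and define $S_t$ by $\partial_th_t=2h_t(S_t\,\cdot,\cdot)$. Suppose that at each point there is a basis, orthogonal for all $h_t$, in which $S_t$ is diagonal with entries $s_i(t)$. Suppose all the numbers $s_is_j$ and $s_i'+s_i^2$ lie in $[c_1,c_2]$. Then, as $R\to\infty$, the sectional curvatures of $dt^2+R^2h_t$ lie in $[-c_2-O(R^{-1}),\,-c_1+O(R^{-1})]$.
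\end{lemma}

\begin{proof}
The shape operator $S_t$ and the Levi-Civita connection of the level sets do not depend on $R$. Rescale the given basis to an orthonormal basis $u_i$ for $R^2h_t$.

By the Riccati equation, the curvature terms with two factors $\partial_t$ are given by $-(\partial_tS_t+S_t^2)$. By the Codazzi equation, the terms with one factor $\partial_t$ are covariant derivatives of $S_t$ along the $u_i$, and so they are $O(R^{-1})$. By the Gauss equation, the remaining terms are given by $-S_t\wedge S_t$ together with the intrinsic curvature, which is $O(R^{-2})$.

Up to $O(R^{-1})$, the curvature operator is therefore diagonal in the basis $\partial_t\wedge u_i$, $u_i\wedge u_j$, with eigenvalues $-(s_i'+s_i^2)$ and $-s_is_j$. The sectional curvatures lie between its extreme eigenvalues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pinching}]
Put $b=1+\frac1m$ and fix a small $\eta>0$. Take $F$ from Theorem \ref{thm:expanding}(1) with $T=\log\La$ large. The metric $F^*g$ is $\Gamma$-invariant. Write $F^*g=g(e^{2TS}\cdot,\cdot)$, where $S$ is a smooth field of $g$-symmetric endomorphisms. For large $T$ the eigenvalues of $S$ lie in $[1-\eta,b+\eta]$.

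For large $T$ there is also a smooth function $\sigma:[0,T]\to[0,1+\eta]$ that vanishes near both ends and has $|\sigma'|\leq\eta$ and $\int_0^T\sigma=T$. Set
\[
S_t=I+\sigma(t)(S-I),\qquad h_t=g\Big(\exp\Big(2\int_0^tS_u\,du\Big)\cdot,\cdot\Big),\qquad0\leq t\leq T.
\]
Then $h_t=e^{2t}g$ near $t=0$, and $h_t=e^{2(t-T)}F^*g$ near $t=T$. So the rule $h_{t+T}=F^*h_t$ extends $h_t$ to a smooth family of metrics on $H$ for all $t\in\R$. Let
\[
X=(H\times\R,\ dt^2+R^2h_t).
\]
This manifold is complete and simply connected. The map $\iota(p,t)=(F(p),t-T)$ is an isometry of $X$, and $\Gamma$ acts by isometries on the region $t\geq0$.

For $0\leq t\leq T$ all the $S_t$ are diagonal in an eigenbasis of $S$. Their eigenvalues satisfy $1-2\eta\leq s_i\leq b+2\eta$ and $|s_i'|\leq\eta$. Apply Lemma \ref{lem:curvature} on $M\times[0,T]$ and use the isometry $\iota$. For large $R$ we find that all sectional curvatures of $X$ lie in
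\[
[-b^2-O(\eta),\ -1+O(\eta)].
\]
For small $\eta$, a constant rescaling of the metric gives the stated bounds.

It remains to compare $X$ with $\C\mathbf H^{m+1}$. The latter is the group $H\rtimes\R$ with a left invariant metric. So it is bi-Lipschitz to
\[
Y=(H\times\R,\ dt^2+\delta_{e^t}^*g),
\]
on which $\Gamma$ and $\iota'(p,t)=(\delta_\La p,t-T)$ act by isometries. With $\psi$ from Proposition \ref{prop:conjugacy}, define the homeomorphism
\[
\Xi:X\to Y,\qquad\Xi(p,t)=(\psi(p),t).
\]
It commutes with $\Gamma$ and satisfies $\Xi\circ\iota=\iota'\circ\Xi$.

On the slab $0\leq t\leq3T$, the group $\Gamma$ acts cocompactly and isometrically for both metrics. So $\Xi$ and $\Xi^{-1}$ are uniformly continuous there. Every point is moved into $T\leq t\leq2T$ by a power of $\iota$, or of $\iota'$. Hence $\Xi$ and $\Xi^{-1}$ are uniformly continuous everywhere. A uniformly continuous map between length spaces is coarsely Lipschitz, and so $\Xi$ is a quasi-isometry.
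\end{proof}

\begin{remark}
For $m=1$, Theorem \ref{thm:expanding}(2) lowers the top exponent but gives too little control of the bottom one to improve the pinching. So nothing here conflicts with \cite{Pansu09}. The argument also leaves the quaternionic and octonionic hyperbolic spaces open. Their horizontal distributions have corank greater than one, and Gray stability does not apply to them.
\end{remark}

\end{document}
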